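\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}\newcommand{\dd}{\mathsf d}
\newcommand{\br}{\mathbb R}\newcommand{\bH}{\mathbb H}\newcommand{\bS}{\mathbb S}
\newcommand{\mS}{\mathscr S}\newcommand{\mZ}{\mathscr Z}\newcommand{\mE}{\mathscr E}
\newcommand{\mL}{\mathscr L}\newcommand{\mR}{\mathscr R}\newcommand{\mK}{\mathscr K}
\newcommand{\mO}{\mathscr O}\newcommand{\sN}{\mathsf N}\newcommand{\sA}{\mathsf A}

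\begin{document}

\title[Stable slices of limit sets]{Stable slices of Kleinian limit sets in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga<\SO^\circ(d,1)$ be a Zariski dense convex cocompact subgroup with critical exponent $\delta$, and let $1\le k\le d-2$. We show that the limit set meets every member of a non-empty open set of spheres of codimension $k$ if and only if $\delta>k$. In that case, its image under every $C^1$ submersion to $\br^k$ has non-empty interior, and $\Ga$ has a somewhere dense orbit in the space of geodesic planes of codimension $k$. The proof is an induction on the codimension, based on unipotent dynamics on $\Ga\ba\SO^\circ(d,1)$.
\end{abstract}

\maketitle

\section{Introduction}
Let $G=\SO^\circ(d,1)$ with $d\ge3$, and let $\Ga<G$ be a Zariski dense convex cocompact subgroup, with limit set $\La\subset\bS^{d-1}$ and critical exponent $\delta=\dim\La$. For $1\le k\le d-2$, denote by $\mS_k$ the space of round spheres of codimension $k$ in $\bS^{d-1}$. The $\Ga$-orbits in $\mS_k$ parametrize the geodesic planes of codimension $k$ in $\Ga\ba\bH^d$.

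A sphere which misses $\La$ has a discrete orbit, so all the dynamics takes place in the closed set of spheres which meet $\La$. We determine when this set has an interior point.

\begin{theorem}\label{main}
Suppose that $\delta>k$. For any $0<\e<\delta-k$, there is a non-empty open $\Ga$-invariant subset $\mO\subset\mS_k$ such that
$$\dim(S\cap\La)\ge\delta-k-\e\quad\text{for every }S\in\mO.$$
\end{theorem}

Here $\dim$ is Hausdorff dimension. The intersections survive $C^1$-perturbations of the sphere, and this leads to the following characterization.

\begin{theorem}\label{equiv}
The following are equivalent:
\begin{enumerate}
\item $\delta>k$;
\item the set $\{S\in\mS_k:S\cap\La\ne\emptyset\}$ has non-empty interior;
\item some $\Ga$-orbit in $\mS_k$ is somewhere dense;
\item $f(\La)$ has non-empty interior whenever $f$ is a $C^1$ map from an open subset of $\bS^{d-1}$ to $\br^k$ which has rank $k$ at some point of $\La$.
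\end{enumerate}
\end{theorem}

In particular, if $\La\subset\br^{d-1}$ has dimension greater than $k$, then its orthogonal projection to \emph{every} $k$-dimensional subspace contains a ball. There is also a consequence for thin groups.

\begin{cor}\label{thin}
Let $q$ be an integral quadratic form of signature $(d,1)$, and let $\Ga<\SO(q,\mathbb Z)$ be Zariski dense and convex cocompact, with $\delta>k$. For any $\e>0$, there are infinitely many $\Ga$-orbits of rational spheres of codimension $k$ whose stabilizers in $\Ga$ have critical exponent at least $\delta-k-\e$.
\end{cor}

For a lattice, all orbit closures in $\mS_k$ are described by Ratner's theorem \cite{Ra2}. In infinite volume, such descriptions have been obtained on suitable open sets of spheres, by McMullen--Mohammadi--Oh \cite{MMO} and Benoist--Oh \cite{BO} for acylindrical $3$-manifolds, and by Lee--Oh \cite{LO2} for manifolds with Fuchsian ends. In those works the spheres meet $\La$ for a topological reason: they pass through different components of its complement. No such reason is available when $\La$ is, say, a Cantor set. We do not classify the orbit closures inside $\mO$.

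The condition $\delta>k$ is familiar from measure theory. By the Marstrand--Mattila theorems \cite{Ma}, it implies that the spheres meeting $\La$ form a set of positive measure. Mohammadi--Oh \cite{MO1} and Maucourant--Schapira \cite{MS} showed that it implies ergodicity of the Burger--Roblin measure under unipotent subgroups of codimension $k$ in a horospherical subgroup. That \emph{all} projections of a self-conformal set have the expected dimension is known, under irrationality or non-linearity assumptions, from \cite{HS}, \cite{BJ}, \cite{Py}; see \cite{ARW}, \cite{JS} for recent work on the regularity of projections of self-similar measures. As for interior points, Peres--Schlag \cite{PS} find them in almost every projection of a set of dimension greater than $2k$, and Moreira--Yoccoz \cite{MY} find them in differences of regular Cantor sets in the line after a perturbation. Theorem \ref{equiv} involves no perturbation and no exceptional set, and it holds at the sharp threshold in every codimension.

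\medskip
\noindent{\bf On the proofs.}
Fix a sphere $S$, and consider the translates $\ga^{-1}S$, where $\ga o$ lies near the plane spanned by $S$, at distance $t$ from a base point $o$. We must show that if their number has grown at nearly the expected rate $e^{(\delta-k)t}$ for a long time, then it continues to do so. We count them with weights, chosen in Section \ref{s.tame} so that no sphere of any dimension grows much faster than expected.

There are two possibilities. If many of the translates nearly coincide, then reversing one of them gives many near returns of $S$ to itself, and these sustain the growth. Otherwise the translates are spread out at all scales (Section \ref{s.rec}). A dichotomy of this kind is used in finite volume by Lindenstrauss--Mohammadi \cite{LM}. In the second case we pass to a limit measure on $\Ga\ba G$ which is quasi-invariant under a unipotent subgroup, and apply Ratner's shearing argument \cite{Ra1}, with a ratio ergodic theorem as in \cite{MO2}. The return times need not be thick. As Lee--Oh observed in the topological setting \cite{LO1}, it is enough that their renormalizations be Zariski dense; Lemma \ref{good} is the form of this property which we need.

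The shearing gives only one new direction of invariance. For $k\ge2$ the limit may therefore live on the orbits of larger spheres, and it is necessary to control \emph{all} of those, including the ones with closed orbits. This is the main difficulty. We deal with it by induction on the codimension, modifying the weights at each step so that every sphere either has nearly maximal growth or is uniformly negligible (Theorem \ref{ind}).

\section{Notation and weighted orbit counting}
We may assume that $\Ga$ is torsion-free and that $o\in\hull\La$. Fix $R_0\ge2$ such that $\hull\La$ lies within $R_0-1$ of $\Ga o$, and set $|\ga|=\dist(o,\ga o)$. We write $\dd$ for the Euclidean distance on $\bS^{d-1}\subset\br^d$ in the ball model centered at $o$, and for the resulting Hausdorff distance on $\mS_j$, $0\le j\le d-1$. Put
$$\delta_j=\max(\delta-j,0).$$
We also use the upper half-space model, with $o=(0,1)$, and the notation:
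\begin{itemize}
\item $n_v(z)=z+v$ and $a_t(z)=e^{-t}z$ for $z,v\in\br^{d-1}$, and $M=\SO(d-1)$;
\item $S_U=U\cup\{\infty\}$ for a linear subspace $U\subset\br^{d-1}$;
\item $\Omega_+=\{[g]\in\Ga\ba G:g\infty\in\La\}$ and $\Omega=\{[g]:g0,g\infty\in\La\}$.
\end{itemize}
If $K\subset\Omega_+$ is compact, then $\bigcup_{t\ge0}Ka_{-t}$ is relatively compact.

By \cite{Su}, $\#\{\ga:|\ga|\le t\}\asymp e^{\delta t}$, and the Patterson--Sullivan measure of a ball of radius $r\le1$ centered in $\La$ is comparable to $r^\delta$. The $M$-invariant Bowen--Margulis--Sullivan probability measure $\mathsf m$ has support $\Omega$ and is ergodic for $\{a_t\}$ \cite{Wi}. Hence Patterson--Sullivan almost every $z$ is \emph{typical}, meaning that $\{[g]a_t\}_{t\ge0}$ equidistributes to $\mathsf m$ for every $g$ with $g0=z$.

A sphere $S$ is \emph{$R$-central} if $\dist(o,\hull S)\le R$, and \emph{central} if it is $2R_0$-central. Set
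$$\Ga_R(S,t)=\{\ga\in\Ga:\dist(\ga o,\hull S)\le R,\ ||\ga|-t|\le R\},\qquad\Ga(S,t)=\Ga_{R_0}(S,t).$$
For each $R$ there is $R'$ such that, for $R$-central $S$ and $t\ge R'$,
\begin{equation}\label{pert}
\dd(S,S')\le Re^{-t}\quad\Longrightarrow\quad\Ga_R(S,t)\subset\Ga_{R'}(S',t).
\end{equation}
If $U$ has codimension $j\ge1$, a central $S\in\mS_j$ has two \emph{charts} $g$, one for each hemisphere. They lie in a fixed compact subset of $G$ and satisfy $gS_U=S$. For $\ga\in\Ga(S,t)$, the point $\ga o$ is within $O(1)$ of $gn_ua_to$ for one of the two charts and some $u\in U$ with $|u|\le1$.

A \emph{potential} is a bounded Lipschitz function $\psi:\mathrm T^1\bH^d\to(-\infty,0]$ which is invariant under $\Ga$ and under the flip. We regard it also as an $M$-invariant function on $\Ga\ba G$. Its \emph{weights} are
$$\om(y,y')=\exp\int_{[y,y']}\psi,\qquad\om(\ga)=\om(o,\ga o),\qquad\om(\Sigma)=\sum_{\ga\in\Sigma}\om(\ga).$$
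They are symmetric, at most $1$, and multiplicative along geodesics. Moving $y$ and $y'$ by a bounded distance changes $\om(y,y')$ by a bounded factor, since geodesics converge exponentially (cf.\ \cite[Chapter 3]{PPS}). Put
$$Z_R(S,t)=\om(\Ga_R(S,t)),\qquad Z(S,t)=\om(\Ga(S,t)).$$
Implied constants may depend on $\Ga$, $\psi$, $\e$ and $R$, but not on spheres or times.

\begin{lemma}\label{split}
For each $R$ there is an integer $L$ with the following property. If $S$ is $R$-central and $s,t\ge L$, then each $\ga\in\Ga_R(S,s+t)$ equals $\ga_1\ga_2$, where
$$\ga_1\in\Ga(S,s),\qquad\ga_2\in\Ga_{R+R_0}(\ga_1^{-1}S,t),\qquad\om(\ga)\asymp\om(\ga_1)\om(\ga_2).$$
\end{lemma}
\begin{proof}
If $L$ is large, the point of $[o,\ga o]$ at distance $s$ from $o$ is within $1$ of $\hull S$. Take $\ga_1o$ within $R_0-1$ of this point.
\end{proof}

Applying the lemma once, and then twice, gives an integer $L'$ such that, for $R$-central $S$ and large $t$,
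\begin{equation}\label{shift}
Z_R(S,t+L)\ll Z(S,t),\qquad Z_R(S,t+L')\ll\max_{\ga\in\Ga(S,L)}Z(\ga^{-1}S,t).
\end{equation}

\begin{lemma}\label{reduce}
Let $\mZ\subset\mS_j$ be $\Ga$-invariant and let $c\ge0$. If $Z(S,t)\ll e^{ct}$ for central $S\in\mZ$, then $Z_R(S,t)\ll e^{ct}$ for every $R$ and all $S\in\mZ$.
\end{lemma}
\begin{proof}
The segments $[o,\ga o]$, $\ga\in\Ga_R(S,t)$, all pass within $O(1)$ of the projection of $o$ to $\hull S$. Translate an orbit point near this projection to $o$. As $\om\le1$, we are reduced to an $O(1)$-central sphere, and \eqref{shift} applies.
\end{proof}

We call $\psi$ \emph{$\e$-tame} if, for every $R$ and every $0\le j\le d-1$,
$$Z_R(S,t)\ll e^{(\delta_j+\e)t}\qquad\text{for all }S\in\mS_j,\ t\ge0.$$
The same bound then holds with $o$ replaced by any point within bounded distance of $\hull\La$. We call a sphere $S$ \emph{$c$-large} if every $\xi\in\bS^{d-1}$ has a neighborhood $\mathcal N$ in $\bH^d\cup\bS^{d-1}$ such that, for some $R$,
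$$\sum\big\{\om(\ga)e^{-c|\ga|}:\dist(\ga o,\hull S)\le R,\ \ga o\notin\mathcal N\big\}=\infty.$$
This property is $\Ga$-invariant. The statement proved by induction is the following.

\begin{theorem}\label{ind}
For each integer $0\le j<\delta$ there is $\sigma_j>0$ such that, for every $\e>0$, there are an $\e$-tame potential and a proper $\Ga$-invariant subset $\mZ_j\subset\mS_j$ satisfying:
\begin{enumerate}
\item every sphere in $\mS_j-\mZ_j$ is $(\delta_j-\e)$-large;
\item $Z_R(S,t)\ll e^{(\delta_j-\sigma_j)t}$ for every $R$ and all $S\in\mZ_j$.
\end{enumerate}
\end{theorem}

\section{Tame potentials}\label{s.tame}
The construction below is a variant of the local entropy averages of Hochman--Shmerkin \cite{HS}.

\begin{prop}\label{base}
Theorem \ref{ind} holds for $j=0$, with $\mZ_0=\emptyset$ and $\sigma_0=1$.
\end{prop}
\begin{proof}
The tameness bound is automatic in codimensions $0$ and $d-1$. Fix $1\le j\le d-2$, a subspace $U$ of codimension $j$, and a large constant $R$. Let $T$ be large, with $e^T$ an integer, and let $D=\{(u,e^{-T}):u\in U,\ |u|\le\sqrt d\}$. Choose a Lipschitz function $\chi$ with $1_{[0,R]}\le\chi\le1_{[0,R+1]}$ on $[0,\infty)$, and set
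$$Y([g])=1+\sum_{\ga\in\Ga}\chi(\dist(\ga o,gD)),\qquad f=\tfrac1T\log Y.$$
The function $f$ is Lipschitz and compactly supported.

Let $[g]\in\Omega$ and $r\ge e^{-T}$. There are $O((re^T)^\delta)$ orbit points within $R+1$ of $g\{(v,e^{-T}):|v|\le r\}$. A random rotation of $U$ passes within $O(e^{-T})$ of a given $v$ with probability $O((|v|e^T)^{-j})$. Summing over dyadic $r$ gives $\int_MY([g]m)\,dm\ll Te^{\delta_jT}$. By Jensen's inequality, $\int f\,d\mathsf m<\delta_j+\e/2$ if $T$ is large.

Next we claim that if $g$ is a chart of a central $S\in\mS_j$, and $x_\ga=[g]n_{u_\ga}$ corresponds to $\ga\in\Ga(S,t)$ in this chart, then
\begin{equation}\label{kraft}
\sum_\ga\exp\Big(-\int_0^tf(x_\ga a_s)\,ds\Big)\ll_Te^{\e t/2}.
\end{equation}
For $s\in[0,T)$, take nested partitions of $U$ into cubes of side $e^{-s-iT}\ge e^{-t}$. Call a cube occupied if it contains some $u_\ga$. Let $b_i(\ga)$ be the number of occupied cubes of level $i+1$ in the cube of level $i$ containing $u_\ga$. A cube of the last level contains $O_T(1)$ of the $u_\ga$, so $\sum_\ga\prod_ib_i(\ga)^{-1}\ll_T1$. Each occupied cube gives an orbit point at the corresponding height, and each orbit point arises from boundedly many cubes. Hence $b_i(\ga)\le CY(x_\ga a_{s+iT})$, with $C$ independent of $T$. By convexity, the term of \eqref{kraft} indexed by $\ga$ is $\ll_T\frac1T\int_0^T\prod_iY(x_\ga a_{s+iT})^{-1}ds$. The sum is therefore $\ll_TC^{t/T}$, which proves the claim for large $T$.

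Now define
$$\psi_j(x)=-\Big(\max_{m\in M}\frac1L\int_0^Lf(xma_s)\,ds-\delta_j-\frac\e2\Big)^+.$$
By ergodicity and equicontinuity in $m$, $\int\psi_j\,d\mathsf m\to0$ as $L\to\infty$. Moreover,
$$\int_0^t\psi_j(xa_s)\,ds\le(\delta_j+\e/2)t-\int_0^tf(xa_s)\,ds+O(1).$$
Let $\psi$ be the sum of all the $\psi_j$ and their flips. It is $\e$-tame by \eqref{kraft} and Lemma \ref{reduce}. Since $\mathsf m$ is flip-invariant, $\int\psi\,d\mathsf m>-\e$ for large $L$.

Given $\xi$, there is a set of typical points of positive measure, bounded away from $\xi$, on whose rays from $o$ the weight of the initial segment of length $t$ is uniformly $\gg e^{-\e t}$. At distance $t$ these rays pass near $\gg e^{\delta t}$ orbit points. Hence $\bS^{d-1}$ is $(\delta-\e)$-large.
\end{proof}

\section{Non-concentration at record times}\label{s.rec}
From now until the end of the proof of Theorem \ref{ind}, we fix $1\le j<\delta$ and assume that theorem for $j-1$. Set $p=d-1-j$, $\kappa=\delta_j-\delta_{j+1}>0$, and
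$$\tau=\frac\kappa{20d},\quad\alpha=\frac\tau{16},\quad\vartheta=\frac\alpha{10^4},\quad\beta=\frac\vartheta{10d^2},\quad\sigma=\min\Big(\beta^2,\frac{\sigma_{j-1}}3\Big).$$
Let $0<\e\le\sigma^2$, and let $\psi$ and $\mZ_{j-1}$ be given by the induction hypothesis. Spheres have codimension $j$ unless stated otherwise.

\begin{lemma}\label{span}
Let $t$ be large in terms of $R$. Let $S$ be $R$-central, and let $\Sigma\subset\Ga_R(S,t)$ satisfy $\om(\Sigma)\ge e^{(\delta_j-\tau)t}$. Then there is $\Sigma_0\subset\Sigma$ with $p+2$ elements such that
$$\dd(S,S')\le e^{-t/2}\max_{\ga\in\Sigma_0}\dd(\ga^{-1}S,\ga^{-1}S')\quad\text{whenever }\Sigma_0\subset\Ga_R(S',t).$$
\end{lemma}
\begin{proof}
Let $\hat\ga$ be the endpoint of the ray from $o$ through $\ga o$. Outside a ball of fixed radius about $\widehat{\ga^{-1}}$, the map $\ga$ is $O(e^{-t})$-Lipschitz and takes values within $O(e^{-t})$ of $\hat\ga$. The diameters of $\ga^{-1}S$ and $\ga^{-1}S'$ are bounded below. So we can choose $z_\ga\in S$ within $O(e^{-t})$ of $\hat\ga$, independently of $S'$, such that
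\begin{equation}\label{zg}
\dd(z_\ga,S')\ll e^{-t}\,\dd(\ga^{-1}S,\ga^{-1}S').
\end{equation}

Let $E\subset\br^d$ be the affine span of $S$, and let $s=t/(8d)$. Suppose that all $z_\ga$ lie within $e^{-2s}$ of a hyperplane of $E$ which meets $S$. Then they lie within $O(e^{-s})$ of some $S''\in\mS_{j+1}$, which we may take to have diameter at least $e^{-s}$. If we split $\ga$ at distance $s$ by Lemma \ref{split}, the first factor belongs to $\Ga_{O(1)}(S'',s)$. Tameness gives $\om(\Sigma)\ll e^{(\delta_j+\e)t-\kappa s}$, contrary to the hypothesis.

We can therefore choose $p+2$ of the $z_\ga$, each at distance at least $e^{-2s}$ from the affine span of the preceding ones. Every point of $S$ is an affine combination of them with coefficients $O(e^{2(p+1)s})=O(e^{t/4})$. By \eqref{zg}, its distance to the affine span of $S'$ is $\ll e^{-3t/4}\max_{\ga\in\Sigma_0}\dd(\ga^{-1}S,\ga^{-1}S')$. Since $E$ is uniformly transverse to $\bS^{d-1}$, the same bound holds for $\dd(S,S')$.
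\end{proof}

We measure concentration by
$$Z^m(S,t)=\sup_{Q\in\mS_j}\om\{\ga\in\Ga(S,t):\dd(\ga^{-1}S,Q)\le e^{-m}\}.$$

\begin{lemma}\label{recursion}
If $S$ is central, $t$ and $\ell$ are large, and $m\ge\ell$, then
$$Z^m(S,t+\ell)\ll e^{(\delta_j-4\alpha)\ell}Z(S,t)+e^{(\delta_j+\e)\ell}Z^{m+\ell/3}(S,t).$$
\end{lemma}
\begin{proof}
Fix $Q$. For $P=\ga^{-1}S$ with $\ga\in\Ga(S,t)$, let
$$\Sigma(P)=\{w\in\Ga_{2R_0}(P,\ell):\dd(w^{-1}P,Q)\le e^{-m}\}.$$
By Lemma \ref{split}, it suffices to bound $\sum_\ga\om(\ga)\om(\Sigma(\ga^{-1}S))$. Call $P$ rich if $\om(\Sigma(P))\ge e^{(\delta_j-4\alpha)\ell}$. The spheres which are not rich give the first term.

Going through the rich spheres in decreasing order of $\om(\Sigma(P))$, select a maximal $e^{-m-\ell/3}$-separated family $P_1,\dots,P_r$, and put $\Sigma_i=\Sigma(P_i)$. The rich spheres contribute at most $Z^{m+\ell/3}(S,t)\sum_i\om(\Sigma_i)$. By \eqref{pert}, every $\Sigma_i^{-1}$ lies in $\Ga_{O(1)}(Q,\ell)$. By Lemma \ref{span} and separation, $\om(\Sigma_i\cap\Sigma_{i'})<e^{(\delta_j-\tau)\ell}$ for $i\ne i'$. So for $r'\le\min(r,e^{3\tau\ell/4})$, inclusion--exclusion gives
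$$\tfrac12\sum_{i\le r'}\om(\Sigma_i)\le\om\Big(\bigcup_{i\le r'}\Sigma_i\Big)\ll e^{(\delta_j+\e)\ell}.$$
This forces $r'\ll e^{(\tau/4+\e)\ell}$. Hence $r'=r$ is allowed, and we obtain the second term.
\end{proof}

Let $S$ be central, $\la\in[\e,\sigma]$, and $c=\delta_j-\la$. An integer $N$ is a \emph{$\la$-record} of $S$ if
$$e^{-cN}Z(S,N)\ge\max\big(1,e^{-ct}Z(S,t)\big)\quad\text{for all integers }0\le t\le N.$$
The record is \emph{resonant} if
\begin{equation}\label{res}
Z^{N/4}(S,t)>e^{(\delta_j-5\la/\beta)t}\quad\text{for some integer }t\in[\beta N,2\beta N].
\end{equation}

\begin{prop}\label{frost}
If $N$ is a non-resonant $\la$-record of $S$, then for integers $0\le s,m\le\beta N$, uniformly in $\la$,
$$Z^m(S,N-s)\ll(e^{-\alpha m}+e^{-\e N})\,e^{-(\delta_j-\la)s}Z(S,N).$$
\end{prop}
\begin{proof}
We may assume that $m$ is large. Put $t_0=N-s$, $m_0=m$, and
$$\ell_i=\lfloor\min(m_i,\beta N)\rfloor,\qquad t_{i+1}=t_i-\ell_i,\qquad m_{i+1}=m_i+\ell_i/3.$$
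Stop at the first $I$ with $t_I\le2\beta N$. Then $t_I\ge\beta N$ and $m_I\ge N/4$. By Lemma \ref{recursion} and the record property, the numbers $z_i=e^{c(N-t_i)}Z^{m_i}(S,t_i)/Z(S,N)$ satisfy
$$z_i\le e^{-2\alpha\ell_i}+e^{3\la\ell_i}z_{i+1}.$$
We have $\ell_0+\dots+\ell_{i-1}\le\min(3m_i,N)\le2\ell_i/\beta$ and $6\la/\beta\le\alpha$. Therefore
$$z_0\le\sum_{i<I}e^{-\alpha\ell_i}+e^{3\la N}z_I.$$
The sum is $O(e^{-\alpha m})$, because $\ell_i$ grows geometrically except during the last $O(1/\beta)$ steps. Non-resonance and $Z(S,N)\ge e^{cN}$ give $z_I\le e^{-4\la N}$.
\end{proof}

Let $\mE_N$ be the set of central spheres which satisfy \eqref{res} for some $\la\in[\e,\sigma]$. For such a sphere, let $\Sigma\subset\Ga(S,t)$ be a set of weight at least $e^{(\delta_j-5\la/\beta)t}$ witnessing \eqref{res}. If $N$ is large, then for all $\ga,\ga'\in\Sigma$,
\begin{equation}\label{return}
\begin{gathered}
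\dd(\ga^{-1}S,\ga'^{-1}S)\le2e^{-N/4},\qquad\dd(\ga'\ga^{-1}S,S)\ll e^{t-N/4},\\
\Sigma^{-1}\subset\Ga_{R_1}(\ga^{-1}S,t).
\end{gathered}
\end{equation}
Here $R_1\ge2R_0$ is a constant given by \eqref{pert}.

\begin{lemma}\label{cover}
For large $N$, the set $\mE_N$ is covered by $e^{\vartheta N}$ sets of diameter at most $e^{-N/5}$.
\end{lemma}
\begin{proof}
For $S\in\mE_N$, choose $t$ and $\Sigma$ as above, pick $\ga_0\in\Sigma$, and put $Q=\ga_0^{-1}S$. As $5\sigma/\beta\le\tau$, Lemma \ref{span} applies to $(S,\Sigma)$ and to $(Q,\Sigma^{-1})$, and gives subsets $\Sigma_1$ and $\Sigma_2$. There are at most $e^{\vartheta N}$ possibilities for $(t,\ga_0,\Sigma_1,\Sigma_2)$. If $S'$ has the same data as $S$, and $Q'=\ga_0^{-1}S'$, then by \eqref{return}
\begin{align*}
\dd(S,S')&\le e^{-t/2}\big(\dd(Q,Q')+4e^{-N/4}\big),\\
\dd(Q,Q')&\le e^{-t/2}\big(\dd(S,S')+O(e^{t-N/4})\big).
\end{align*}
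Hence $\dd(S,S')\ll e^{-N/4}$.
\end{proof}

\section{Unipotent blowup and a new direction of invariance}
Fix a subspace $U$ of dimension $p$. Let $V=U^\perp$, and let $B(r)$ be the ball of radius $r$ about $0$ in $U$. For $x\in\Ga\ba G$, set
$$\om_t(x)=\exp\int_0^t\psi(xa_s)\,ds,\qquad\rho(x,v)=\lim_{t\to\infty}\frac{\om_t(xn_va_{-t})}{\om_t(xa_{-t})}.$$
The limit exists, and it is comparable to the ratio at time $t$ once $e^t\gg|v|$. The operators
$$\sN_vf(x)=\rho(x,v)f(xn_v),\qquad\sA_tf(x)=e^{pt}\om_t(x)f(xa_t)$$
define actions of $\br^{d-1}$ and $\br$, and $\sN_v\sA_t=\sA_t\sN_{e^tv}$. For a subspace $W$, we call a Radon measure $\nu$ \emph{$W$-invariant} if $\nu\circ\sN_w=\nu$ for all $w\in W$. In that case $\nu_t:=\nu\circ\sA_t$ is also $W$-invariant. We identify measures on $\Ga\ba G$ with their lifts to $G$.

For $g$ in a compact set, $K\subset\Ga\ba G$ compact, $r\ge1$ and $t\ge0$, we have
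\begin{equation}\label{compare}
e^{(\dim W-p)t}\int_{w\in W,\,|w|\le r}\sN_w\sA_t1_K([g])\,dw\ll Z_R(gS_W,t)
\end{equation}
for some $R$. Indeed, each $\ga$ accounts for a set of $w$ of diameter $O(e^{-t})$, on which $\om_t([g]n_w)\asymp\om(\ga)$. For the same reason, if $K$ is large in terms of $R$, the left side is $\gg$ the weight of the orbit points within $R$ of $\{gn_wa_to:w\in W,\ |w|\le r/2\}$.

The action of $U$ on $\Ga\ba G$ is free, because $\Ga$ has no parabolic elements. A $U$-invariant measure is an integral of ergodic ones with the same cocycle $\rho$ \cite{GS}. For an ergodic measure $\eta$ and $f,f_0\in L^1(\eta)$ with $\eta(f_0)\ne0$, Hochman's ratio ergodic theorem for free non-singular actions of $\br^p$ \cite{Ho} states that
\begin{equation}\label{ratio}
\lim_{r\to\infty}\frac{\int_{B(r)}\sN_uf(x)\,du}{\int_{B(r)}\sN_uf_0(x)\,du}=\frac{\eta(f)}{\eta(f_0)}\qquad\text{for $\eta$-almost every }x.
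\end{equation}

\begin{prop}\label{blow}
Let $\nu\ne0$ be a $U$-invariant measure on $\Omega_+$. Suppose that for each compact $K\subset G$, uniformly in $s\ge0$ and $Q\in\mS_j$,
\begin{align}
\nu_{-s}(K)&\ll e^{-(\delta_j-\sigma)s},\label{h1}\\
\nu_{-s}\{g\in K:\dd(gS_U,Q)<e^{-s}\}&\ll e^{-(\delta_j-\sigma+\alpha)s}.\label{h2}
\end{align}
Then a set of positive measure of the ergodic components of $\nu$ are $W$-invariant for some $W\supset U$ of dimension $p+1$, depending on the component.
\end{prop}

We begin with some reductions. Fix $f_0\in C_c(\Ga\ba G)$ with $0\le f_0\le1$ and $\nu(f_0)>0$. The hypotheses persist when components are discarded, so we may assume that every component satisfies $\eta(f_0)=1$. By \eqref{h1} and the Borel--Cantelli lemma, almost every $\eta$ satisfies
\begin{equation}\label{comp}
\eta_{-s}(K)\ll_{\eta,K}e^{-(\delta_j-2\sigma)s}.
\end{equation}
Let $V_\eta$ be the closed subgroup of those $v\in V$ for which $\eta\circ\sN_v$ is proportional to $\eta$. If it contains a line $\br v$, then $\eta\circ\sN_{yv}=e^{by}\eta$ for some $b\in\br$. But
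$$\eta(\sN_{\pm e^sv}f_0)=\eta_{-s}(\sN_{\pm v}\sA_sf_0)\ll e^{ps}$$
by \eqref{comp}, so $b=0$. Suppose now that the proposition fails. Then $V_\eta$ is discrete almost surely. After discarding more components, we may assume for some $0<r_0<1/2$ that
\begin{equation}\label{disc}
\text{no $V_\eta$ contains a vector $v$ with }0<|v|\le r_0.
\end{equation}

Normalize $\bar\nu=f_0\nu$ to be a probability measure. Write $\nu_x$ for the component of $x$, and $\mu_x$ for the measure $\sN_uf_0(x)\,du$ on $U$. Put $\theta=\alpha/(16d^2)$, and fix a large $\ell$ with $e^\ell$ an integer. Given $\zeta>0$, call $t$ \emph{good} for $x$ if
$$\mu_x\{u\in B(e^t):u\text{ is farther than }e^{t-\ell}\text{ from }H\}>\zeta\,\mu_x(B(4e^t))$$
for every $H\subset U$ which is a hypersphere, a hyperplane or a point. Otherwise $t$ is \emph{bad}. For $T\in\ell\mathbb N$, let $X_T$ be the set of $x$ for which at most $\theta T/\ell$ of the times $\ell,2\ell,\dots,T$ are bad.

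\begin{lemma}\label{good}
If $\ell$ is large, then $\liminf_{T\to\infty}\bar\nu(X_T)\ge1-O(\zeta)$.
\end{lemma}
\begin{proof}
Let $I_0\ni0$ be a cube in $U$ of diameter $e^T$. By invariance,
$$1-\bar\nu(X_T)\asymp e^{-pT}\int\mu_x\{u\in I_0:xn_u\notin X_T\}\,d\nu(x).$$
The integrand vanishes unless $xa_{-T}$ lies in a fixed compact set $K$.

Fix $x=[g]$, and subdivide $I_0$ successively into cubes of diameter $e^t$, for $t=T-\ell,\dots,0$. Note that $\mu_{xn_u}$ is proportional to a translate of $\mu_x$. So if a cube $I$ of diameter $e^t$ contains some $u$ such that $t$ is bad for $xn_u$, there is $H_I$ such that the part of $I$ farther than $e^{t-\ell}$ from $H_I$ has at most $\zeta$ times the mass of the $4e^t$-neighborhood of $I$. Call the points of this part exceptional at $t$. For each $t$, the exceptional points have mass $\ll\zeta\mu_x(B(5e^T))$. By Markov's inequality, the same is true of the points which are exceptional at more than $\theta T/(2\ell)$ times. They contribute $O(\zeta)$ to $1-\bar\nu(X_T)$.

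Each remaining $u$ lies within $e^{t-\ell}$ of $H_I$ for at least $\theta T/(2\ell)$ of the cubes $I$ containing it. To a cube $I$ of diameter $e^t$ and center $u_I$ which meets $\supp\mu_x$, attach the point $y_I=g(u_I,e^t)$. It is within $O(1)$ of $\Ga o$, because $g\infty\in\La$. By tameness, the sum of $\om(y_I,y_{I'})$ over the subcubes $I'$ of the next level which meet $\supp\mu_x$ is at most $Ce^{(\delta_j+\e)\ell}$, with $C$ independent of $\ell$. The sum over those within $e^{t-\ell}$ of $H_I$ is at most $Ce^{(\delta_j-\kappa+\e)\ell}$, by tameness in codimension $j+1$. (If $H_I$ has radius less than $e^{t-\ell}$, replace it by a hyperplane meeting it.) Multiplying over the levels and summing over the possible sets of times, we find that the remaining points have mass at most
$$C_1^{T/\ell}e^{(\delta_j+\e-\kappa\theta/2)T}\,\om_T(xa_{-T})^{-1},$$
with $C_1$ independent of $\ell$. Their contribution is $\ll C_1^{T/\ell}e^{(\delta_j+\e-\kappa\theta/2)T}\nu_{-T}(K)$. Since $2\sigma<\kappa\theta/2$, this tends to $0$ by \eqref{h1} when $\ell$ is large.
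\end{proof}

Fix an integer $J$ with $2^J\ge4\delta/\alpha$, and put $T_i=2^iT$. Fix $\zeta$ so small that $\bar\nu(\bigcap_{i=0}^JX_{T_i})\ge3/4$ for all large $T\in\ell\mathbb N$.

Using a left-invariant metric on $G$, let $\mathcal V_t(r)$ be the set of $h$ such that both $h$ and $a_tha_{-t}$ are within $r$ of $e$. For small $r$, such an $h$ is the product of a similarity $O(r)$-close to $e$ and a special conformal map with parameter $O(re^{-t})$. Consequently:
\begin{itemize}
\item for $|z|\le10e^t$, we have $hn_z=n_{h(z)}h_z$ with $h_z$ within $O(r)$ of $e$; in particular, $Dh(z)=\mathrm{Id}+O(r)$;
\item writing $z=u+v\in U\oplus V$, the sphere $hS_U$ has the equation
\begin{equation}\label{eqn}
v=v_h+X_hu+|z|^2b_h,\qquad|v_h|,\ \|X_h\|,\ e^t|b_h|\ll r.
\end{equation}
\end{itemize}
Near the origin, $hS_U$ is thus the graph of a function $q_h:B(4e^t)\to V$. Put $\Delta_t(h)=\sup|q_h|$.

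\begin{lemma}\label{drift}
There is a set $E_1\subset\supp f_0$ with $\bar\nu(E_1)\ge3/4$ and the following property. For each $r_1>0$ there is $r>0$ such that, if $x,xh\in E_1$, $h\in\mathcal V_t(r)$ and $t$ is good for $x$, then
$$\Delta_t(h)\le r_0\quad\Longrightarrow\quad\Delta_t(h)\le r_1.$$
\end{lemma}
\begin{proof}
Call $x$ generic if \eqref{ratio} holds with $\eta=\nu_x$ for all $f\in C_c(\Ga\ba G)$. If $x$ and $xn_v$ are both generic, then, since $\sN_v$ commutes with the $\sN_u$,
\begin{equation}\label{equiv2}
\nu_x\circ\sN_v=\nu_x(\sN_vf_0)\,\nu_{xn_v}.
\end{equation}
Let $K_1$ be a compact neighborhood of $\{xn_v:x\in\supp f_0,\ |v|\le1\}$. Choose $C$ with $\bar\nu\{x:\nu_x(K_1)<C\}>0.9$, and let $\zeta'$ be much smaller than $\zeta/C$. By Lusin's theorem, there is a compact set $E\subset K_1$ of generic points on which $x\mapsto\nu_x$ is continuous, with $\nu(K_1-E)$ as small as we wish. By \eqref{ratio} and Egorov's theorem, there is then $E_1\subset E\cap\supp f_0$ with $\bar\nu(E_1)\ge3/4$ such that, uniformly for $x\in E_1$ and large $s$,
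\begin{equation}\label{egorov}
\begin{aligned}
\int_{B(s)}\sN_u1_{K_1}(x)\,du&\le C\mu_x(B(s)),\\
\int_{B(s)}\sN_u1_{K_1-E}(x)\,du&\le\zeta'\mu_x(B(s)).
\end{aligned}
\end{equation}

Suppose that the conclusion fails. Then there is a sequence of $x$, $y=xh$ and $t$, whose index we suppress, with $r\to0$ and $r_1<\Delta_t(h)\le r_0$. Necessarily $t\to\infty$. By \eqref{eqn}, a subsequence of the functions $q_h(e^tu)$ converges uniformly on $B(4)$ to a non-zero polynomial $Xu+|u|^2b$. The zero set $H$ of one of its non-zero coordinates is a hypersphere, a hyperplane or a point. Apply goodness to $e^tH$. We get $r_2>0$ such that, along the sequence,
$$\mu_x\{u\in B(e^t):|q_h(u)|\ge r_2\}>\zeta\mu_x(B(4e^t)).$$

Define $z=z(u)\in U$ by $h(z)=u+q_h(u)$. The map $u\mapsto z$ has derivative close to the identity, and
$$yn_z=xn_u\,n_{q_h(u)}h_z,\qquad h_z\to e.$$
If one of $xn_u$ and $yn_z$ lies in $\supp f_0$, then both lie in $K_1$. Also $\rho(y,z)\asymp\rho(x,u)$, since the corresponding backward segments of length $t$ have endpoints within bounded distance of each other. By \eqref{egorov},
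\begin{align*}
\mu_x\{u\in B(e^t):yn_z\notin E\}&\ll\zeta'\mu_y(B(2e^t))\\
&\ll\zeta'\int_{B(4e^t)}\sN_u1_{K_1}(x)\,du\le C\zeta'\mu_x(B(4e^t)),
\end{align*}
with constants depending only on $\psi$. The set of $u\in B(e^t)$ with $xn_u\notin E$ has mass at most $\zeta'\mu_x(B(4e^t))$.

So there is $u$ with $xn_u,yn_z\in E$ and $r_2\le|q_h(u)|\le r_0$. In the limit we obtain points $x',x'n_v\in E$ with $v\in V$ and $r_2\le|v|\le r_0$. By continuity, $\nu_{x'}=\lim\nu_x=\lim\nu_y=\nu_{x'n_v}$. Together with \eqref{equiv2}, this contradicts \eqref{disc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blow}]
Let $F\subset G$ be a lift of $E_1\cap\Omega_+\cap\bigcap_{i=0}^JX_{T_i}$, contained in a compact set independent of $T$. Then $\nu(F)\ge1/2$ for large $T$. Choose a compact $K\subset G$, independent of $T$, such that $Fa_{-t}\subset\Ga K$ for all $t\ge0$. Set
$$F_i(\ga)=\{g\in F:ga_{-T_i}\in\ga K\},\qquad\Sigma_i=\{\ga:F_i(\ga)\ne\emptyset\}.$$

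We claim that for each $\ga\in\Sigma_i$, the spheres $\ga^{-1}gS_U$, $g\in F_i(\ga)$, are covered by $O(e^{\alpha T_i/8})$ balls of radius $e^{-T_i}$.

For fixed small $r'$, the set $F_i(\ga)$ is covered by $O(1)$ sets $g_0\mathcal V_{T_i}(r')$ with $g_0\in F_i(\ga)$. We work in one of them. For $h,h'\in\mathcal V_{T_i}(r')$ and $0\le t\le T_i$, put
$$\|h-h'\|_t=e^t\|X_h-X_{h'}\|+e^{2t}|b_h-b_{h'}|.$$
We have $h^{-1}h'\in\mathcal V_t(O(r'))$. The distance from a point $z\in h'S_U$ with $|z|\le5e^t$ to $hS_U$ is comparable to the difference of the right sides of the two equations \eqref{eqn}. Hence
$$\Delta_t(h^{-1}h')+r'\asymp\|h-h'\|_t+r'.$$
Take $r_3$ to be a small multiple of $r_0$. Apply Lemma \ref{drift} with $r_1$ a small multiple of $e^{-2\ell}r_3$, and then choose $r'$ sufficiently small. The result is that, if $g_0h,g_0h'\in F$ and $t$ is good for $[g_0h]$,
$$\|h-h'\|_t\le r_3\quad\Longrightarrow\quad\|h-h'\|_{t+\ell}\le r_3.$$
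We may also assume that $\mathcal V_{T_i}(r')$ has $\|\cdot\|_\ell$-diameter at most $r_3$.

Sort the points according to their sets of bad times, into at most $2^{T_i/\ell}$ classes. Within a class, a set of $\|\cdot\|_t$-diameter at most $r_3$ has $\|\cdot\|_{t+\ell}$-diameter at most $r_3$ when $t$ is good. When $t$ is bad, it is a union of at most $e^{d^2\ell}$ such sets. We end with at most $2^{T_i/\ell}e^{d^2\theta T_i}\le e^{\alpha T_i/8}$ sets of $\|\cdot\|_{T_i}$-diameter at most $r_3$. On each of them, the coefficients $(e^{-T_i}v_h,X_h,e^{T_i}b_h)$ of $a_{T_i}hS_U$ vary by $O(e^{-T_i})$. Since $\ga^{-1}g_0a_{-T_i}\in K$, the claim follows.

If $g\in F_i(\ga)\cap F_{i+1}(\ga')$, then $\ga^{-1}\ga'\in\Ga_{O(1)}(\ga^{-1}gS_U,T_i)$ and $\om(\ga')\asymp\om(\ga)\om(\ga^{-1}\ga')$. The claim, \eqref{pert} and tameness give $\om(\Sigma_{i+1})\ll e^{(\delta_j+\e+\alpha/8)T_i}\om(\Sigma_i)$. Since $\om(\Sigma_0)\ll e^{\delta T}\le e^{\alpha T_J/4}$, we get
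\begin{equation}\label{words}
\om(\Sigma_J)\ll e^{(\delta_j+\e+3\alpha/8)T_J}.
\end{equation}

On the other hand, let $F'$ be the part of $F_J(\ga)$ corresponding to one ball of the claim, with center $Q$, and put $F''=\ga^{-1}F'a_{-T_J}$. Then
$$\nu(F')\asymp e^{pT_J}\om(\ga)\,\nu_{-T_J}(F'').$$
As $F'$ is bounded, $F''$ has $\gg e^{pT_J}$ disjoint translates $F''n_u$ with $u\in B(1)$. They have comparable $\nu_{-T_J}$-measures, and they all lie in a single set of the form appearing in \eqref{h2}. So $\nu(F')\ll\om(\ga)e^{-(\delta_j-\sigma+\alpha)T_J}$. Summing over the balls and over $\ga$, and using \eqref{words}, we obtain
$$\tfrac12\le\nu(F)\ll e^{(\e+\sigma-\alpha/2)T_J}.$$
This is false for large $T$.
\end{proof}

\begin{prop}\label{grow}
For each $\ell_0\ge1$ there are $\ell_1$ and $N_1$ with the following property. If $N\ge N_1$ is a non-resonant $\la$-record of a central sphere $S$, where $\la\in[\e,\sigma]$, then
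$$Z(S,N+\ell)\ge e^{(\delta_j-2\e)\ell}Z(S,N)\quad\text{for some integer }\ell\in[\ell_0,\ell_1].$$
\end{prop}
\begin{proof}
Suppose not. Then there are spheres $S_i$ with non-resonant records $N_i\to\infty$ for which the inequality fails whenever $\ell_0\le\ell\le i$. Let $g_i$ be a chart of $S_i$ carrying at least half of $Z(S_i,N_i)$. Let $\phi\ge0$ be a compactly supported Lipschitz function on $U$ which equals $1$ on $B(2)$, and set
$$\nu^i(f)=\frac1{Z(S_i,N_i)}\int_U\phi(u)\,\sN_u\sA_{N_i}f([g_i])\,du.$$
By \eqref{compare}, its converse, \eqref{shift} and the record property, a subsequence converges vaguely to a Radon measure $\nu\ne0$. Composing $\nu^i$ with $\sN_u$, $u\in U$, translates $\phi$ by $e^{-N_i}u$, so $\nu$ is $U$-invariant. A point of $\supp\nu$ has bounded backward orbit, and so lies in $\Omega_+$. By \eqref{compare} and Lemma \ref{split}, the record property gives \eqref{h1}, Proposition \ref{frost} gives \eqref{h2}, and our assumption gives $\nu_t(K)\ll_Ke^{(\delta_j-2\e)t}$ for $t\ge0$.

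By Proposition \ref{blow}, some component $\eta$ is $W$-invariant for a subspace $W$ of codimension $j-1$, satisfies \eqref{comp}, and satisfies
\begin{equation}\label{future}
\sum_{t\in\mathbb N}e^{-(\delta_j-\e)t}\eta_t(K)<\infty\quad\text{for every compact }K.
\end{equation}
Average the identity $\eta_{-s}(\sN_w\sA_sf_0)=1$ over the unit ball of $W$. By \eqref{compare},
$$1\ll e^{-s}\int_KZ_R(gS_W,s)\,d\eta_{-s}(g),$$
with $K$ and $R$ independent of $s$. By \eqref{comp}, we have $Z_R(gS_W,s)\gg e^{(\delta_{j-1}-2\sigma)s}$ on a set of positive $\eta_{-s}$-measure. Fix a large integer $s$. Since $2\sigma<\sigma_{j-1}$, these spheres $gS_W$ are not in $\mZ_{j-1}$, and so they are $(\delta_{j-1}-\e)$-large.

Use largeness with $\xi=g\infty$, together with the converse of \eqref{compare}. We find $r$ and a compact $K$ such that
$$\sum_{t\in\mathbb N}e^{-(\delta_j-\e)t}\int_{w\in W,\,|w|\le r}\sN_w\sA_t1_K([g])\,dw=\infty$$
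on a set of positive $\eta_{-s}$-measure. Integrating against $\eta_{-s}$ contradicts \eqref{future}.
\end{proof}

\section{A recurrent set of spheres}
We now build an analogue of the recurrent compact sets of Moreira--Yoccoz \cite{MY}. By Proposition \ref{grow} with $\ell_0=1$, there are $N_0$ and $\ell_*$ such that
\begin{equation}\label{next}
\begin{gathered}
\text{a non-resonant $5\e$-record $N\ge N_0$ is followed by}\\
\text{another $5\e$-record in }(N,N+\ell_*].
\end{gathered}
\end{equation}
Fix a large integer $\ell_0\ge10N_0$. For an integer $\ell\ge\ell_0$, let $\mL_\ell$ be the set of $R_0$-central spheres $P$ such that
$$Z_{2R_0}(P,\ell)\ge e^{(\delta_j-3\e)\ell}\quad\text{and}\quad\dd(P,\mE_N)\ge3e^{-\ell}\ \text{ for }\ell/10\le N\le10\ell.$$

\begin{lemma}\label{find}
There are $\ell_1$ and $N_1$ such that, with $\mL=\bigcup_{\ell_0\le\ell\le\ell_1}\mL_\ell$, every non-resonant $\la$-record $N\ge N_1$ of a central sphere $S$ satisfies
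$$\om\{\ga\in\Ga(S,N):\ga^{-1}S\in\mL\}\ge e^{-\e N}Z(S,N).$$
\end{lemma}
\begin{proof}
Let $\pi$ be the distribution of $\ga^{-1}S$ when $\ga\in\Ga(S,N)$ is chosen with probability proportional to $\om(\ga)$. Take $\ell$ from Proposition \ref{grow}. By Lemma \ref{split},
$$\int Z_{2R_0}(P,\ell)\,d\pi(P)\gg e^{(\delta_j-2\e)\ell}.$$
By Lemma \ref{cover}, the spheres failing the second condition in the definition of $\mL_\ell$ lie in $O(\ell e^{10\vartheta\ell})$ balls of radius $e^{-\ell/50}$. By Proposition \ref{frost}, they have $\pi$-measure $O(e^{-\alpha\ell/100})$ once $N_1$ is large. The integrand is $O(e^{(\delta_j+\e)\ell})$. Hence $\pi(\mL_\ell)\gg e^{-3\e\ell}$, and it remains to increase $N_1$.
\end{proof}

Let $\mR_\ell$ be the smallest subset of $\mS_j$ which contains the open $e^{-\ell}$-ball about each point of $\mL_\ell$, and which contains the open $e^{-N/5}$-ball about $S$ whenever $S\in\mR_\ell\cap\mE_N$ and $N>10\ell$. Set
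$$\mR=\bigcup_{\ell_0\le\ell\le\ell_1}\mR_\ell,\qquad\mO=\Ga\mR,\qquad\mZ_j=\mS_j-\mO.$$
The sets $\mR$ and $\mO$ are open.

A point of $\mR_\ell$ is reached from one of the initial balls by finitely many jumps. Each jump takes place within the $e^{-N/5}$-neighborhood of one of the sets of Lemma \ref{cover}. If a neighborhood is used twice, the intervening jumps can be omitted. Since $\sum_{N>10\ell}3e^{(\vartheta-1/5)N}<e^{-\ell}$, it follows that
\begin{equation}\label{trap}
\text{every point of $\mR_\ell$ is within $2e^{-\ell}$ of }\mL_\ell.
\end{equation}
In particular, the spheres of $\mR_\ell$ are central, and they avoid $\mE_N$ for $\ell/10\le N\le10\ell$.

Put $N_2=\max(\ell_1,N_1)+\ell_*$, $r_*=e^{-N_2}$ and $\e_1=25\e/\beta$. Let $\mK_0$ be the set of spheres whose open $r_*$-ball is contained in $\mR$. It contains $\mL$.

\begin{prop}\label{recur}
There is a set $\mK\supset\mK_0$ of central spheres, at positive distance from $\mZ_j$, with the following property. For each $S\in\mR\cup\mK$ there are $t\in[\beta\ell_0,N_2]$ and $\Sigma\subset\Ga_{R_1}(S,t)$ such that
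$$\om(\Sigma)\ge e^{(\delta_j-\e_1)t}\qquad\text{and}\qquad\Sigma^{-1}S\subset\mK.$$
If $S\in\mK-\mK_0$, we can arrange that $\Sigma^{-1}S\subset\mK_0$.
\end{prop}
\begin{proof}
Let $S\in\mR_\ell$. By \eqref{trap}, \eqref{pert} and \eqref{shift}, $Z(S,\ell-L)\gg e^{(\delta_j-3\e)\ell}$ for a constant $L$. An integer $N\le\ell$ maximizing $e^{-(\delta_j-5\e)N}Z(S,N)$ is then a $5\e$-record, and tameness forces $N\ge\ell/10$. By \eqref{next}, there is a $5\e$-record $N\in[\ell/10,N_2]$ which is either resonant or at least $N_1$.

\medskip\noindent{\bf Case 1:} $N$ is not resonant.
Lemma \ref{find} gives $\Sigma$, with $t=N$ and $\Sigma^{-1}S\subset\mK_0$.

\medskip\noindent{\bf Case 2:} $N$ is resonant.
Then $S\in\mE_N$, so $N>10\ell$, and $\mR$ contains the $e^{-N/5}$-ball about $S$. Take $t$ and $\Sigma$ as in \eqref{return}. Since $t\le2\beta N$, we have $\ga'\ga^{-1}S\in\mK_0$ for all $\ga,\ga'\in\Sigma$.

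\medskip
Let $\mK$ consist of $\mK_0$ and all the spheres $\ga^{-1}S$, $\ga\in\Sigma$, arising in Case 2. By \eqref{return}, the set $\Sigma^{-1}$ serves for these additional spheres, and sends them into $\mK_0$. So $\mK$ lies in finitely many translates of $\mK_0$, and is at positive distance from the invariant set $\mZ_j$.
\end{proof}

\begin{lemma}\label{few}
For each $R$ and all large integers $t$, the $R$-central spheres $S\in\mZ_j$ with $Z_R(S,t)\ge e^{(\delta_j-\sigma/3)t}$ are covered by $e^{2\vartheta t}$ sets of diameter at most $e^{-t/12}$. Moreover, $\mZ_j\ne\mS_j$.
\end{lemma}
\begin{proof}
By \eqref{shift}, after translating by an element of a fixed finite set, we may assume that $S$ is central and $Z(S,t-L')\gg e^{(\delta_j-\sigma/3)t}$. By tameness, $S$ has a $\sigma$-record $N\in[t/2,t]$. No translate of $S$ lies in $\mL$, so this record is resonant by Lemma \ref{find}. The first assertion now follows from Lemma \ref{cover}.

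Suppose that $\mZ_j=\mS_j$. By the induction hypothesis there is a $(\delta_{j-1}-\e)$-large sphere $gS_W$, where $W=U\oplus\br v$. Hence there are $r$ and $R$ such that, for infinitely many $t$,
$$\sum_{y\in e^{-t}\mathbb Z,\ |y|\le r}Z_R(gn_{yv}S_U,t)\ge e^{(\delta_j+1-2\e)t}.$$
By the first assertion, all but $O(e^{(2\vartheta+11/12)t})$ of the terms are less than $e^{(\delta_j-\sigma/3)t}$. Every term is $O(e^{(\delta_j+\e)t})$. This is a contradiction.
\end{proof}

\section{Change of potential and conclusion}
Fix $S\in\mR\cup\mK$ and $\xi\in\bS^{d-1}$. Let $b$ be the Busemann function at $\xi$ which vanishes at $o$ and increases away from $\xi$. We define a Markov chain $g_0=e,g_1,g_2,\dots$ in $\Ga$. Given $g_i$, take $t$ and $\Sigma$ from Proposition \ref{recur} for the sphere $g_i^{-1}S$, and discard those $\ga\in\Sigma$ with $b(g_i\ga o)<b(g_io)+1$. The discarded segments $[o,\ga o]$ follow the ray to $g_i^{-1}\xi$ for a distance $t/2-O(1)$, so their total weight is $O(e^{(\delta_j+\e)t/2})$. Choose $\ga$ among the remaining elements with probability proportional to $\om(\ga)$, and set $g_{i+1}=g_i\ga$. As $\ell_0$ is large, this probability is at most $2\om(\ga)e^{-(\delta_j-\e_1)t}$.

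The steps are bounded, and each increases $b$ by at least $1$. So the paths $(g_io)$ are uniform quasi-geodesics. They stay within $2R_0$ of $\hull S$ and outside a fixed neighborhood of $\xi$. Put
$$c=\delta_j-2\e_1,\qquad\Phi(\ga)=\om(\ga)e^{-c|\ga|}.$$
The function $\Phi$ plays the role of a Margulis function \cite{EM}.

\begin{lemma}\label{chain}
For all $h\in\Ga$ and $i,m\ge0$, we have $\mathbb P(g_{i+m}=g_ih\mid g_i)\le2^{-m}\Phi(h)$.
\end{lemma}
\begin{proof}
Let $P$ be central. Sort the elements $\ga\in\Ga_{R_1}(P,t)$ by the integer part $s$ of the Gromov product of $\ga o$ and $ho$ at $o$. Let $y$ be the point of $[o,ho]$ at distance $s$ from $o$. Then
$$\om(\ga)\om(\ga^{-1}h)\asymp\om(h)\,\om(y,\ga o)^2,\qquad|\ga^{-1}h|=|h|+t-2s+O(1).$$
Using $\om\le1$, tameness at $y$, and $2c>\delta_j+\e$, we get
$$\sum_{\ga\in\Ga_{R_1}(P,t)}\om(\ga)\Phi(\ga^{-1}h)\ll\Phi(h)\sum_{s\le t+R_1}e^{(\delta_j+\e)(t-s)-c(t-2s)}\ll e^{ct}\Phi(h).$$
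The constants do not depend on $\ell_0$, and $t\ge\beta\ell_0$. Hence, for every $h$,
$$\mathbb E\big(\Phi(g_{i+1}^{-1}h)\mid g_i\big)\le\tfrac12\Phi(g_i^{-1}h).$$
Iterate this inequality and use $\Phi(e)=1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{ind}.}
We complete the induction step, with the set $\mZ_j$ defined above. Let $T$ be a large integer. In this proof, implied constants do not depend on $T$ unless indicated.

Call a central sphere $P\in\mZ_j$ \emph{heavy} if $Z_{2R_0}(P,12T)\ge e^{12(\delta_j-\sigma/3)T}$. By Lemma \ref{few}, there is a set $\mathscr C\subset\mZ_j$ with at most $e^{24\vartheta T}$ elements such that each heavy sphere is within $e^{-T}$ of $\mathscr C$. By \eqref{pert}, there is $R$ such that the set $\mathcal W_0=\bigcup_{Q\in\mathscr C}\Ga_R(Q,T)$ contains $\Ga_{2R_0}(P,T)$ for all heavy $P$. Let $\mathcal W=\mathcal W_0\cap\mathcal W_0^{-1}$.

For a unit tangent vector $v$, let $y_\pm(v)$ be the endpoints of the geodesic segment of length $T$ centered at $v$. Set
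\begin{gather*}
D(v)=\inf_{\ga\in\Ga,\,w\in\mathcal W}\max\big(\dist(y_-(v),\ga o),\ \dist(y_+(v),\ga wo)\big),\\
\chi=T\min\big(1,(R_0+1-D)^+\big).
\end{gather*}
Then $\psi'=\psi-\chi$ is an $\e$-tame potential. Denote its weights by $\om'$ and its sums by $Z'$.

\medskip\noindent{\bf Step 1:} \emph{the spheres of $\mZ_j$ satisfy \textup{(2)} for $\psi'$, with $\sigma_j=\sigma/4$.}

Let $S\in\mZ_j$ be central and $\ga\in\Ga(S,t)$. As in Lemma \ref{split}, choose $\ga_0=e$ and $\ga_i\in\Ga(S,iT)$, for $iT\le t-T$, with $\ga_io$ within $R_0-1$ of the point of $[o,\ga o]$ at distance $iT$. Cut the segment into blocks of length $13T$, and consider a block beginning at a given $\ga_i$.

The possible endpoints $\ga_{i+13}$ for which $\ga_i^{-1}S$ or $\ga_{i+1}^{-1}S$ is not heavy satisfy
$$\sum\om(\ga_i^{-1}\ga_{i+13})\ll e^{(\delta_j+\e)T+12(\delta_j-\sigma/3)T}.$$
If both spheres are heavy, then $\ga_i^{-1}\ga_{i+1}\in\mathcal W$, and the integral of $\chi$ over the block is at least $T$. These choices have total $\psi'$-weight $\ll e^{-T+13(\delta_j+\e)T}$. For large $T$, the sum of the two bounds is at most $e^{13(\delta_j-\sigma/4)T}$. Multiplying over the blocks gives $Z'(S,t)\ll_Te^{(\delta_j-\sigma/4)t}$, and Lemma \ref{reduce} applies.

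\medskip\noindent{\bf Step 2:} \emph{the spheres of $\mO$ are $(c-\e)$-large for $\psi'$.}

By invariance and Proposition \ref{recur}, we may assume $S\in\mK$. Fix $\xi$ and run the chain. By the Morse lemma, $[o,g_mo]$ lies within $O(1)$ of $\{g_io:i\le m\}$. Suppose that $\chi(v)\ne0$ for a vector $v$ tangent to this segment, at distance at least $T$ from its ends. Then there are $i<i'$ such that $g_io$ and $g_{i'}o$ are within $O(1)$ of the two points $y_\pm(v)$. Hence $g_i^{-1}g_{i'}\in B\mathcal WB$, for a finite set $B\subset\Ga$ independent of $T$. Each $i$ accounts in this way for a set of $v$ of length $O(1)$.

Given $g_i$, such an element $g_i^{-1}g_{i'}$ lies in one of the sets
$$\Ga_{R'}(g_i^{-1}S,T)\cap\Ga_{R'}(\ga Q,T),\qquad\ga\in B,\ Q\in\mathscr C,$$
with $R'$ independent of $T$. Here $g_i^{-1}S\in\mK$ and $\ga Q\in\mZ_j$, and $\mK$ is at positive distance from $\mZ_j$. So by Lemma \ref{span}, each of these sets has $\psi$-weight less than $e^{(\delta_j-\tau)T}$. By Lemma \ref{chain}, the probability that some $i'$ exists for a given $i$ is
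$$\ll e^{(24\vartheta-\tau+2\e_1)T}\le e^{-\tau T/2}.$$
Therefore $\mathbb E\int_{[o,g_mo]}\chi\ll T^2+mTe^{-\tau T/2}$.

Fix $T$ large. For all large $m$, with probability at least $1/2$,
$$\om'(g_m)\ge e^{-\e m}\om(g_m)\ge e^{-\e|g_m|}\om(g_m).$$
By Lemma \ref{chain}, the values $h$ of $g_m$ for which this holds satisfy
$$\sum_h\om'(h)e^{-(c-\e)|h|}\ge\sum_h\Phi(h)\ge2^{m-1}.$$
All the points $ho$ lie near $\hull S$ and outside a fixed neighborhood of $\xi$. So $S$ is $(c-\e)$-large.

\medskip
Finally, $\mZ_j$ is proper by Lemma \ref{few}, $\sigma_j$ does not depend on $\e$, and $\delta_j-(c-\e)=(50/\beta+1)\e$ can be made arbitrarily small. This completes the induction. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Carry out the construction with $j=k$. The set $\mO$ is open, invariant and non-empty. For $S\in\mR$, the chain converges to a random point $z_\infty\in S\cap\La$. If $\dd(z_\infty,z)\le e^{-t}$, then the chain passes within $O(1)$ of the point at distance $t$ on the ray from $o$ to $z$. By Lemma \ref{chain}, this has probability $O(e^{-ct})$. The mass distribution principle gives $\dim(S\cap\La)\ge c=\delta-k-2\e_1$, and $\e_1$ is arbitrarily small. \qed

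\medskip
\noindent{\bf Proof of Theorem \ref{equiv}.}
Assume (1). Each sphere of $\mO$ contains two points of $\La$, and so equals $gS_U$ for some $[g]\in\Omega$. If $[g]\{a_t\}$ is dense in $\Omega$, then the closure of $\Ga gS_U$ contains $\mO$. This gives (3). Since $\Ga$ acts properly discontinuously on the open set of spheres missing $\La$, (3) implies (2).

We next show that (1) implies (4). Choose coordinates in which $f$ has rank $k$ at $z_0\in\La\cap\br^{d-1}$. For $z$ near $z_0$, regard $E(z)=z+\ker Df(z)$ as a sphere through $\infty$. Fix $[g_*]\in\Omega$ with $g_*S_U\in\mR$, and $R>\dist(o,g_*o)+2R_0+1$. Call a point $(z,r)\in\bH^d$ \emph{marked} if there is $\ga\in\Ga$ with
$$\dist((z,r),\ga o)<R\qquad\text{and}\qquad\ga^{-1}E(z)\in\mR.$$
This is an open condition. If $z\in\La$ is typical and $g$ is a similarity with $g0=z$ and $gS_U=E(z)$, then $[g]a_t$ accumulates at $[g_*]$. So there are marked points arbitrarily close to $(z_0,0)$.

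Let $(z,r)$ be marked. Run the chain from $\ga^{-1}E(z)$, with $\xi=\ga^{-1}\infty$. The corresponding spheres lie in $\mK_0$ at least every second step. After a bounded number of steps we obtain $\ga'\in\Ga$, and a point $(z',r')$ within $2R_0$ of $\ga'o$, such that
$$\ga'^{-1}E(z)\in\mK_0,\qquad z'\in E(z),\qquad r'\le r/2,\qquad|z'-z|\ll r'.$$
Given $\varsigma>0$, restrict to a ball about $z_0$ on which $Df$ oscillates sufficiently little. Then the fiber of $f$ through $z$ contains a point $z''$ with $|z''-z'|\le\varsigma r'$, and $E(z'')$ makes an angle at most $\varsigma$ with $E(z)$. Thus $\dd(\ga'^{-1}E(z''),\ga'^{-1}E(z))\ll\varsigma$. If $\varsigma$ is small compared with $r_*$, the point $(z'',r')$ is marked. Iterating, we get marked points which stay within $O(r)$ of $z$ and converge to a point of $\La$ in the fiber through $z$. So $f(z)\in f(\La)$ for all $z$ in a non-empty open set on which $f$ is a submersion. This proves (4).

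Finally, suppose that $\delta\le k$. Then $\La$ has finite $k$-dimensional Hausdorff measure, and we claim that it is purely $k$-unrectifiable. This is clear if $\delta<k$. If $\delta=k$ and the claim fails, then $\La$ has an approximate tangent $k$-plane at some point, which is a true tangent plane by Ahlfors regularity. Rescaling about this point and using convex cocompactness, we find that $\La$ lies in a $k$-dimensional sphere. This contradicts Zariski density.

By the Besicovitch--Federer theorem \cite[Chapter 18]{Ma}, in any coordinates with $\infty\notin\La$, almost every orthogonal projection of $\La$ to a $k$-plane is Lebesgue null. So (4) fails. If (2) held, we could place $\infty$ on a sphere of the open set, outside $\La$, and obtain an open set of affine planes of codimension $k$ all meeting $\La$. So (2) fails as well. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{thin}.}
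A rational sphere $S$ corresponds to a primitive integral vector of $\wedge^k\br^{d+1}$, and its $R$-central translates correspond to integral vectors of bounded size. So $S$ has finitely many $R$-central translates for each $R$. Rational spheres are dense, so $\mO$ contains infinitely many of their orbits.

Let $S\in\mO$ be rational and $z\in S\cap\La$. Take $\ga_io\to z$ within bounded distance of a ray in $\hull S$. The spheres $\ga_i^{-1}S$ take finitely many values, so $z$ is a conical limit point of the stabilizer of $S$. The critical exponent of a discrete group is at least the dimension of its conical limit set \cite{Su}, and Theorem \ref{main} finishes the proof. \qed

\begin{thebibliography}{99}
\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Smooth projections of self-similar measures}, arXiv:2607.15635.
\bibitem{BO} Y. Benoist and H. Oh, \emph{Geodesic planes in geometrically finite acylindrical $3$-manifolds}, Ergodic Theory Dynam. Systems 42 (2022).
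\bibitem{BJ} C. Bruce and X. Jin, \emph{Projections of Gibbs measures on self-conformal sets}, Nonlinearity 32 (2019).
\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.
\bibitem{GS} G. Greschonig and K. Schmidt, \emph{Ergodic decomposition of quasi-invariant probability measures}, Colloq. Math. 84/85 (2000).
\bibitem{Ho} M. Hochman, \emph{A ratio ergodic theorem for multiparameter non-singular actions}, J. Eur. Math. Soc. 12 (2010).
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.
\bibitem{LO1} M. Lee and H. Oh, \emph{Topological proof of Benoist--Quint's orbit closure theorem for $\SO(d,1)$}, J. Mod. Dyn. 15 (2019).
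\bibitem{LO2} M. Lee and H. Oh, \emph{Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends}, Geom. Topol. 28 (2024).
\bibitem{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\bH^3$ and $\bH^2\times\bH^2$}, Invent. Math. 231 (2023).
\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{MS} F. Maucourant and B. Schapira, \emph{On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds}, Duke Math. J. 168 (2019).
\bibitem{MMO} C. McMullen, A. Mohammadi and H. Oh, \emph{Geodesic planes in the convex core of an acylindrical $3$-manifold}, Duke Math. J. 171 (2022).
\bibitem{MO1} A. Mohammadi and H. Oh, \emph{Ergodicity of unipotent flows and Kleinian groups}, J. Amer. Math. Soc. 28 (2015).
\bibitem{MO2} A. Mohammadi and H. Oh, \emph{Classification of joinings for Kleinian groups}, Duke Math. J. 165 (2016).
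\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).
\bibitem{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).
\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).
\bibitem{Py} A. Py\"or\"al\"a, \emph{On dissonance and orthogonal projections of self-conformal measures}, arXiv:2511.14493.
\bibitem{Ra1} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).
\bibitem{Ra2} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).
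\bibitem{Wi} D. Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015).
\end{thebibliography}

\end{document}
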